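\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\kk}{\mathfrak k}
\newcommand{\p}{\mathfrak p}
\newcommand{\s}{\mathfrak s}
\newcommand{\z}{\mathfrak z}
\newcommand{\cc}{\mathfrak c}
\newcommand{\tf}{\mathfrak t}
\newcommand{\af}{\mathfrak a}
\newcommand{\uu}{\mathfrak u}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\sltwo}{\mathfrak{sl}_2(\R)}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\Ver}{\mathrm{Ver}}

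\begin{document}

\title[Linearization around leaves with reductive isotropy]{Linearization of Poisson Structures around Leaves with Reductive Isotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when the first jet of a smooth Poisson structure along a compact, simply connected symplectic leaf with reductive isotropy determines the structure near that leaf. The answer depends only on a transgression map and on the noncompact simple factors of the isotropy algebra. For a point, this solves Weinstein's linearization problem for semisimple Lie algebras: linearization always holds exactly when the algebra is compact, or is the sum of a compact one and $\so(2m+1,1)$.
\end{abstract}

\maketitle

\section{Introduction}

Along an embedded symplectic leaf $S$, a Poisson manifold $(M,\pi)$ has a first order approximation, Vorobjev's \emph{linear model} \cite{Vo}. It is built from the symplectic form $\omega_S$ and the transitive Lie algebroid $A_S=T^*M|_S$, and we call this pair the \emph{first jet} along $S$. If $S$ is a point, then $A_S$ is the isotropy Lie algebra $\g$ and the model is $\g^*$. We say that a first jet is \textbf{sufficient} if every smooth Poisson structure with that first jet is isomorphic around $S$ to the linear model. The linearization problem, raised by Weinstein \cite{We1} for points and by Vorobjev for leaves, asks which first jets are sufficient.

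At a point with semisimple isotropy there is no formal obstruction \cite{We1}, but the smooth problem depends on the real form. Conn \cite{Co} proved that compact semisimple algebras are sufficient, and they remain so after adding a one-dimensional center \cite{MoZu}. Weinstein showed that $\sltwo$ and the algebras of real rank at least two are not sufficient \cite{We1,We2}. Neither is $\mathfrak{su}(n,1)$, see \cite[\S4.3]{DZ}. M\u{a}rcu\c{t} and Zeiser \cite{MaZe} found a noncompact sufficient algebra, $\so(3,1)$. To our knowledge, $\so(n,1)$ for $n\geq4$, $\mathfrak{sp}(n,1)$ and $\mathfrak f_{4(-20)}$ have remained undecided. For leaves of positive dimension, the normal form theorems of Crainic and M\u{a}rcu\c{t} \cite{CM} and of M\u{a}rcu\c{t} \cite{Ma} require $A_S$ to come from a \emph{compact} principal bundle, while Davis and Wade \cite{DW} gave non-linearizable examples.

In this paper we solve the problem for compact, simply connected leaves with reductive isotropy. Write $\g=\z\oplus\s$, with $\z$ the center and $\s$ semisimple. Integrating the central part of the curvature of $A_S$ gives a \emph{transgression map}
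\[ \partial:H_2(S;\R)\to\z. \]
Our main result is the following.

\begin{thm}\label{thm:1}
A first jet along a compact, simply connected leaf, with reductive isotropy algebra $\g\neq0$, is sufficient if and only if one of the following holds:
\begin{enumerate}[(a)]
\item $\s$ is compact, and $\partial$ is injective with cokernel of dimension at most one;
\item $\s=\uu\oplus\so(2m+1,1)$ with $\uu$ compact and $m\geq1$, and $\partial$ is bijective.
\end{enumerate}
\end{thm}

Since $\so(1,1)=\R$, for a point the answer takes a simple form.

\begin{thm}\label{thm:2}
A real reductive Lie algebra is sufficient if and only if it is $\uu$ or $\uu\oplus\so(2m+1,1)$, where $\uu$ is compact semisimple, possibly zero, and $m\geq0$.
\end{thm}

Thus $\so(5,1),\so(7,1),\dots$ are sufficient, while $\so(2m,1)$, $\mathfrak{sp}(n,1)$ and $\mathfrak f_{4(-20)}$ are not. The positive half of Theorem \ref{thm:1} is a case of a normal form theorem in which $S$ need not be simply connected.

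\begin{thm}\label{thm:3}
Let $S$ be a compact symplectic leaf such that $A_S$ is the Atiyah algebroid of a connected principal $G$-bundle $P$ with $H^1(P;\R)=H^2(P;\R)=0$. Assume that $G$ has finitely many components, and let $K$ be a maximal compact subgroup. If $G=K$, or if
\[ \g=\cc\oplus\so(n,1),\qquad \kk=\cc\oplus\so(n),\qquad n\text{ odd}, \]
then the first jet along $S$ is sufficient.
\end{thm}

Our starting point is the method by which Brahic and Fernandes \cite{BF} integrate coupling Dirac structures. They view a coupling as a Lie algebroid extension of the tangent bundle of the base, and as a Yang--Mills--Higgs phase space with infinite dimensional structure group. Their obstructions come from transgression along spheres. We apply this method to linearization, as follows:
\begin{enumerate}[(i)]
\item We find flat sections of the extension. They reduce the structure group to $K$, so that $\pi$ becomes a finite dimensional Yang--Mills--Higgs phase space.
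\item We linearize its fiber by induction on $n$. Passing to a transversal lowers $n$ by an even number, so the exceptional case $n=2$ is never reached.
\item In the remaining cases we twist the couplings around a sequence of leaves converging to $S$. The new obstruction is the area of spheres with vanishing transgression.
\end{enumerate}

Several ingredients have earlier sources. Step (i) uses Kuranishi's method \cite{Ku} and is close in spirit to the stability theorem of \cite{CF1}. At a point its conclusion is the Levi decomposition of Monnier and Zung \cite{MoZu}. The reduction to a cohomological equation is as in \cite{CF2}. The flow towards normal matrices in step (ii) was used in \cite{MaZe} for $\so(3,1)$. The obstructions by rank and holonomy in step (iii) are Weinstein's \cite{We1,We2}, and twisting by a Casimir times a $2$-form on the base appears in \cite{DW}. The proofs do not use the Nash--Moser method, nor any of the linearization theorems quoted above.

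\tableofcontents

\section{Couplings around a symplectic leaf}

All cohomology has real coefficients. Two Poisson structures are \emph{isomorphic around $S$} if there is a Poisson diffeomorphism between neighborhoods of $S$ which is the identity on $S$.

\subsection{Dirac structures and couplings}
A Dirac structure $L\subset TM\oplus T^*M$ is a Lie algebroid, with anchor $\sharp$ the projection to $TM$, and its leaves carry closed $2$-forms. For a $2$-form $B$ we write $e^BL=\{(X,\alpha+i_XB):(X,\alpha)\in L\}$. We will use three standard facts (see \cite{CFM}).
\begin{enumerate}[(D1)]
\item If $dB$ vanishes on the leaves of $L$, then $e^BL$ is a Dirac structure with the same leaves, and $B$ is added to their $2$-forms. Where $B$ is closed, $e^B$ is an isomorphism of Lie algebroids.
\item $L$ is the graph of a Poisson structure near every point where the $2$-form of the leaf is non-degenerate.
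\item (Moser's lemma.) If $S$ is a compact leaf of $\pi$ and $\gamma$ is a $1$-form vanishing at the points of $S$, then $e^{d\gamma}\pi$ is isomorphic to $\pi$ around $S$.
\end{enumerate}

A Dirac structure $L$ on a fibration $E\to B$ is a \textbf{coupling} if $L\cap(\Ver\oplus\Ver^0)=0$. By \cite[\S2]{BF}, the fibers then carry a Poisson structure $\pi_V$, and there is a Lie algebroid extension
\begin{equation}\label{eq:ext}
0\to\Ver^*\to L\to TB\to0
\end{equation}
with a canonical vector bundle splitting. Every Dirac structure is a coupling on a small tubular neighborhood of a compact leaf, and $\pi_V$ vanishes along the leaf.

\subsection{Yang--Mills--Higgs phase spaces}
Let $Q\to S$ be a principal $K$-bundle with connection $\theta$, and let $(N,\pi_N)$ be a Hamiltonian $K$-manifold with moment map $\mu$. The Dirac structure
\[ e^{\omega_S+d\langle\mu,\theta\rangle}\bigl(TQ\times\mathrm{graph}(\pi_N)\bigr) \]
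on $Q\times N$ descends to a coupling $Y(Q,\theta,N)$ on $Q\times_KN$, the \textbf{Yang--Mills--Higgs phase space}. If $A_S$ is the Atiyah algebroid of $Q\times_KG$, then $Y(Q,\theta,\g^*)$ is the linear model. Up to isomorphism around $S$, the linear model does not depend on the connection \cite{Vo,CM}.

\subsection{The transgression map}\label{sec:transgression}
Let $S'$ be a leaf of a Poisson manifold, with isotropy algebra $\g_x$ at $x\in S'$. Pull back $T^*M|_{S'}$ to a $2$-sphere in $S'$ and choose a splitting of the anchor. Modulo commutators, the curvature takes values in a flat bundle over the sphere, which is therefore trivial. Its integral does not depend on the splitting and defines
\[ \partial:\pi_2(S',x)\otimes\R\to\g_x/[\g_x,\g_x]. \]
This is the abelianization of the transgression map of \cite{BF} for the extension $T^*M|_{S'}\to TS'$. It is preserved by isomorphisms of Lie algebroids.

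Suppose now that $S$ is simply connected and $\g=\z\oplus\s$ is reductive. Let $G_\s$ be the connected adjoint group of $\s$ and $K_\s$ a maximal compact subgroup. The bundle of centers is flat, hence trivial. So $A_S$ is the fibered product over $TS$ of two algebroids: the Atiyah algebroid of a bundle $P_\s=Q_\s\times_{K_\s}G_\s$, and the central extension of $TS$ by a closed form $\sigma\in\Omega^2(S;\z)$. The map $\partial$ of Theorem \ref{thm:1} is integration of $\sigma$.

The linear model $L_\lin$ lives on $p:E=Q_\s\times_{K_\s}\g^*\to S$. Its leaves are $S_x=P_\s/G_x$, where $G_x\subset G_\s$ is the stabilizer of $x\in\g^*$. Their $2$-forms $\omega_x$ pull back to
\begin{equation}\label{eq:leafform}
\omega_S+d\langle x,\theta\rangle+\langle x,\sigma\rangle\in\Omega^2(P_\s).
\end{equation}
The algebroid of $S_x$ is the Atiyah algebroid of $P_\s\to S_x$, extended by $\sigma$. If $\theta'$ is a connection on this $G_x$-bundle, then $\langle x,\theta-\theta'\rangle$ is basic. Hence
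\begin{equation}\label{eq:area}
\int_c(\omega_x-p^*\omega_S)=\langle x,\partial c\rangle,\qquad c\in\pi_2(S_x)\otimes\R.
\end{equation}

\section{Linearization of couplings I}

In this section we reduce the structure group of the coupling around a leaf to a compact group. No assumption is made on the isotropy algebra.

\begin{thm}\label{thm:levi}
Let $S$ be a compact leaf of $(M,\pi)$. Assume that $A_S$ is the Atiyah algebroid of $Q\times_KG$, where $K\subset G$ is compact and $Q$ is a connected principal $K$-bundle with $H^1(Q)=H^2(Q)=0$. Then $\pi$ is isomorphic around $S$ to $Y(Q,\theta,N)$, where:
\begin{enumerate}[(i)]
\item $N\subset\g^*$ is a ball, with a Poisson structure which vanishes at $0$ and has the same linear part as $\g^*$;
\item the coadjoint action of $K$ on $N$ is Hamiltonian, with $\mu(0)=0$ and $d_0\mu$ the restriction map $\g^*\to\kk^*$.
\end{enumerate}
\end{thm}

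Put $V=\g^*$ and identify a neighborhood of $S$ with a neighborhood of the zero section of $Q\times_KV$. Let $L$ be the pull-back of $\pi$ to $Q\times V$. It is a $K$-invariant coupling over $Q$, defined near the leaf $Q\times0$. It contains $(\xi_{Q\times V},0)$ for all $\xi\in\kk$.

\subsection{Flat sections}
By a \emph{section} we mean a bundle map $\varphi:TQ\to L$ which is right inverse to the projection in \eqref{eq:ext}. It is \emph{flat} if it is a Lie algebroid morphism. The map $TQ\to TQ/K\subset A_S$ defines a $K$-invariant flat section $\varphi_0$ over $Q\times0$.

\begin{prop}\label{prop:flat}
There is a smooth, $K$-equivariant family of flat sections $\varphi_y$, for $y$ near $0$ in $V$, extending $\varphi_0$. Their base maps $q\mapsto(q,u_y(q))$ satisfy $\frac{\partial u_y}{\partial y}\big|_{y=0}=\mathrm{id}_V$.
\end{prop}

\begin{proof}
Set $C^k=\Omega^k(Q;V)\oplus\Omega^{k+1}(Q;V^*)$ for $k\geq-1$. Using the splitting $L=TQ\oplus V^*$, a section is an element $\varphi=(u,a)$ of $C^0$.

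Let $z^A$ denote the linear coordinates on $V$ together with the fiber coordinates on $V^*$. These are cochains of $L$ of degrees $0$ and $1$. An element $\psi\in C^k$ determines a unique derivation $\hat\psi$ of degree $k$, from the cochains of $L$ to $\Omega(Q)$ along $\varphi^*$, which vanishes on $\Omega(Q)$ and has $\hat\psi(z^A)=\psi^A$. Define
\[ F(\varphi)^A=(d\varphi^*-\varphi^*d_L)z^A,\qquad (D_\varphi\psi)^A=\bigl(d\hat\psi-(-1)^k\hat\psi d_L\bigr)z^A. \]
Then $\varphi$ is flat if and only if $F(\varphi)\in C^1$ vanishes. Both $F$ and $D_\varphi$ are $d$ plus terms of order zero, and the coefficients of $D_\varphi$ depend pointwise on $\varphi$. Since $d\varphi^*-\varphi^*d_L$ is the derivation determined by $F(\varphi)$, we have the Bianchi identity
\begin{equation}\label{eq:bianchi}
D_\varphi F(\varphi)=0.
\end{equation}

The operator $D=D_{\varphi_0}$ makes $C^\bullet$ an elliptic complex, and on $C^0$ it is the linearization of $F$. Because $\pi_V$ vanishes along $Q\times0$, the second summand of $C^\bullet$ is a subcomplex. On this subcomplex and on the quotient, $D$ is the de Rham differential twisted by the representations of $A_S$ on the conormal and normal bundles. These are associated with $Q$, so they pull back under $\varphi_0$ to trivial connections. The long exact sequence and $H^1(Q)=H^2(Q)=0$ now give
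\[ H^1(C)=0,\qquad H^0(C)\cong H^0(Q;V)=V. \]

Choose $K$-invariant metrics, let $\mathcal G$ be the Green operator, and put $h=D^*\mathcal G$. We identify $V$ with the harmonic elements of $C^0$. Write $F(\varphi_0+\psi)=D\psi+R(\psi)$, where $R$ has order zero and is at least quadratic. On a Sobolev space of high order, $\psi\mapsto\psi+hR(\psi)$ is an equivariant local diffeomorphism at $0$. For small $y\in V$, let $\psi_y$ be the small solution of
\[ \psi_y+hR(\psi_y)=y. \]
Since $h$ gains one derivative, $\psi_y$ is smooth jointly in $y$ and $q$. Put $\varphi_y=\varphi_0+\psi_y$. The statement on $u_y$ holds because $R$ is quadratic.

It remains to see that $F=F(\varphi_y)$ vanishes. We have $F=(1-Dh)R(\psi_y)=hDR(\psi_y)$, as there are no harmonic elements in degree one. So $D^*F=0$, and \eqref{eq:bianchi} gives
\[ \|F\|_{L^2}\leq c_1\|DF\|_{L^2}=c_1\|(D-D_{\varphi_y})F\|_{L^2}\leq c_2\|\psi_y\|_{C^0}\|F\|_{L^2}. \]
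Hence $F=0$ for small $y$.
\end{proof}

\subsection{Reduction of the structure group}

\begin{proof}[Proof of Theorem \ref{thm:levi}]
Use $(q,y)\mapsto(q,u_y(q))$ as new equivariant coordinates $Q\times N$, with $N\subset V$ a small ball. The flat sections assign to each $X\in\mathfrak X(Q)$ a section $(X,\alpha_X)$ of $L$. This assignment is $C^\infty(Q)$-linear and preserves brackets.

Since $L$ is isotropic, there is a unique $2$-form $B_1$ with $i_XB_1=\alpha_X$ for all $X$, and with $B_1=0$ on $TN\times TN$. It is $K$-invariant. Preservation of brackets means that $i_Xi_{X'}dB_1=0$. Thus $dB_1$ has bidegree $(1,2)$ on $Q\times N$, and it is closed under both $d_Q$ and $d_N$.

As $H^1(Q)=0$, there is a unique $\beta$ of bidegree $(0,2)$ with $d_Q\beta=dB_1$ and zero average over $Q$. The form $d_N\beta$ is constant along $Q$ and has zero average, so it vanishes. Hence $B=B_1-\beta$ is closed and invariant.

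The Dirac structure $e^{-B}L$ contains $TQ$. It is therefore a product $TQ\times L_N$, with $L_N$ a $K$-invariant Dirac structure on $N$. The origin is a leaf of $L_N$, so near it $L_N$ is the graph of a Poisson structure $\pi_N$. By (D1), its isotropy algebra at $0$ is $\g$.

The form $B-\omega_S$ pulls back to zero on $Q\times0$. The radial homotopy gives $B-\omega_S=d\gamma$, with $\gamma$ invariant and vanishing at the points of $Q\times0$. For $\xi\in\kk$ write $\xi$ also for $\xi_{Q\times N}$, and put $\mu_\xi=i_\xi\gamma$. Then $i_\xi B=-d\mu_\xi$. From $(\xi,0)\in L$ we get
\[ (\xi,d\mu_\xi)\in TQ\times L_N. \]
So $\mu_\xi$ is a function on $N$ alone, and $\mu$ is an equivariant moment map with $\mu(0)=0$. Along $Q\times0$ we have $d\mu_\xi=-\alpha_{\xi_Q}$. By the definition of $\varphi_0$, this is the element $\xi\in\g$, which proves (ii).

Finally, $\gamma-\langle\mu,\theta\rangle$ is basic and descends to a $1$-form $\gamma'$ vanishing at the points of $S$. We have $\pi=e^{d\gamma'}Y(Q,\theta,N)$, and (D3) applies.
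\end{proof}

\section{Linearization of the Yang--Mills--Higgs phase space}

We now linearize the Hamiltonian $K$-manifold $N$. The induction forces us to work with parameters.

\subsection{Families}
Write the elements of $W_n=\so(n,1)$ as
\[ x=(A,v)=\begin{pmatrix}A&v\\v^T&0\end{pmatrix},\qquad A\in\so(n),\quad v\in\R^n, \]
and put $|x|^2=\frac12\mathrm{tr}(A^TA)+|v|^2$. We identify $W_n$ with its dual by the form $\frac12\mathrm{tr}(xy)$, and denote the linear Poisson structure by $\pi_W$. The Hamiltonian vector field of the linear function defined by $y$ is $x\mapsto[x,y]$.

\begin{defn}
A \textbf{family} is a Poisson structure $\pi$ on an $\SO(n)$-invariant open subset of $W_n\times\R^d$ such that the parameters $\lambda\in\R^d$ are Casimirs, and the entries of $A$ have the same Hamiltonian vector fields as for $\pi_W$. We write $\pi_\lambda$ for its members.
\end{defn}

A family is $\SO(n)$-invariant, and differs from $\pi_W$ only in the brackets $\{v_i,v_j\}$. Let $\C^k(\pi)$ be the space of invariant $k$-vector fields which involve only the $\partial/\partial v_i$. These are the basic cochains, in the sense of Appendix \ref{app}, of the cotangent algebroid $\A=T^*W_n\times\R^d$ of the family. They form a complex under $d_\pi=[\pi,\cdot\,]$.

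\begin{rem}\label{rem:product}
Let $\cc$ be the Lie algebra of a compact group. Consider a Poisson structure on an open subset of $\cc^*\times W_n\times\R^d$ for which $\lambda$ is a Casimir, and for which the linear functions on $\cc^*$ and the entries of $A$ have their usual linear Hamiltonian vector fields. It has the form $\pi_\cc+\pi'$, where $\pi_\cc$ is the linear structure on $\cc^*$ and $\pi'$ is a $\cc$-invariant family with parameters in $\cc^*\times\R^d$. If $b\in\C^k(\pi')$ is $\cc$-invariant, its coefficients are Casimirs of $\pi_\cc$, so $[\pi_\cc,b]=0$.
\end{rem}

\begin{thm}\label{thm:vanishing}
Let $n$ be odd. Let $\pi$ be a family defined near $(0,0)$ such that $\pi_0$ has linear part $\pi_W$ at the origin. Then every cocycle in $\C^2(\pi)$ is a coboundary near $(0,0)$.
\end{thm}

For $n=1$ we have $\C^2=0$. In the next two subsections we take $n\geq3$ and assume the theorem for all smaller odd values of $n$.

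\subsection{Normal matrices}
Let $\Sigma=\{(A,v):Av=0\}$ be the cone of normal matrices in $W_n$.

\begin{lem}\label{lem:local}
Let $0\neq s\in\Sigma$ and $\mathcal O=\SO(n)\cdot s$. Let $\pi$ be a family defined near $\mathcal O\times0$, with $\pi_0=\pi_W$. Then, near $\mathcal O\times0$:
\begin{enumerate}[(i)]
\item every cocycle in $\C^2(\pi)$ is a coboundary;
\item there is a smooth family of equivariant local diffeomorphisms $\Theta_\lambda$, preserving $A$, with $\Theta_0=\mathrm{id}$ and $(\Theta_\lambda)_*\pi_\lambda=\pi_W$.
\end{enumerate}
\end{lem}

\begin{proof}
The elliptic and hyperbolic parts of $s=(A_0,v_0)$ are $(A_0,0)$ and $(0,v_0)$. So $s$ is semisimple, with centralizer $\mathfrak l=\h\oplus\p'$. Here $\h$ is the Lie algebra of the stabilizer $H\subset\SO(n)$ of $s$, and
\[ \p'=\{w\in\R^n:A_0w=0,\ v_0\wedge w=0\}. \]
A small neighborhood of $s$ in $\mathfrak l$ is complementary to the leaf of $\pi_0$ through $s$. It is therefore a Poisson transversal for $\pi_\lambda$ when $\lambda$ is small. The group $H$ acts on it with moment map the projection to $\h$. For $\lambda=0$ the induced Poisson structure is the linear one of $\mathfrak l$.

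The restriction of $\A$ to a Poisson transversal is the cotangent algebroid of the induced structure. By Proposition \ref{prop:transversal}, it suffices to prove (i) for $H$-invariant cochains on $\mathfrak l\times\R^d$ tangent to $\p'$.

If $v_0\neq0$, then $\p'$ is a line and there are no nonzero $2$-cochains.

If $v_0=0$, then $\p'=\ker A_0$ has odd dimension $n'<n$. Also $H=H'\times\SO(n')$, where $H'$ is a product of unitary groups acting trivially on $\p'$. By Remark \ref{rem:product}, our complex is the $H'$-invariant part of $\C(\pi')$, for a family $\pi'$ on $W_{n'}$ with parameters in $(\h')^*\times\R^d$. At the parameter $(A_0,0)$ this family equals $\pi_W$. The induction hypothesis gives a primitive, and we average it over $H'$. This proves (i).

Each $\partial\pi/\partial\lambda_i$ is a cocycle in $\C^2(\pi)$, so it equals $[\pi,X_i]$ for some $X_i\in\C^1(\pi)$. The vector fields $\partial/\partial\lambda_i+X_i$ then preserve $\pi$ and $A$. Composing their flows gives (ii).
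\end{proof}

\subsection{Proof of Theorem \ref{thm:vanishing}}
Let $c\in\C^2(\pi)$ be a cocycle. We shrink its domain freely. In this proof, \emph{flat} means vanishing to infinite order along $x=0$.

\smallskip
\emph{Step 1: we may assume that $\pi-\pi_W$ and $c$ are flat.}
There is no $\SO(n)$-invariant element of $\wedge^2\R^n$, so $\pi$ vanishes along $x=0$. By equivariance, the linear part of $\{v_i,v_j\}$ is $a(\lambda)$ times its value for $\pi_W$, with $a(0)=1$. For $n=3$ there may also be a term $b(\lambda)\sum_k\epsilon_{ijk}v_k$, with $b(0)=0$. We remove it by adding to $v$ a multiple of $A\in\so(3)\cong\R^3$. After rescaling $v$, the linear part is $\pi_W$ for all small $\lambda$.

The cochains of $\pi_W$ with homogeneous coefficients of degree $k$ form the relative Chevalley--Eilenberg complex of $(\so(n,1),\so(n))$ with values in $S^k\so(n,1)$. Its second cohomology vanishes. For nontrivial irreducible summands this is Whitehead's lemma in relative form \cite[Thm.~28.1]{CE}. For trivial summands there are no nonzero $2$-cochains.

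We can therefore remove the Taylor coefficients of $\pi-\pi_W$ one degree at a time, by flows of elements of $\C^1$ depending smoothly on $\lambda$. Borel's lemma and averaging over $\SO(n)$ give an equivariant change of $v$ after which $\pi-\pi_W$ is flat. The same argument makes $c$ flat after subtracting a coboundary.

\smallskip
For $x\neq0$ put $\rho(x)=|Av|/|x|^2$. This function is invariant under dilations and vanishes exactly on $\Sigma$.

\smallskip
\emph{Step 2: we may assume that $c=0$ on a cone $\{\rho\leq\varepsilon\}$, with $0<\varepsilon<\frac14$.}
Rescale the coefficients by
\[ \pi^t(x)=t^{-1}\pi(tx),\qquad c^t(x)=c(tx). \]
Then $\pi^t$ is a family with parameters $(\lambda,t)$, equal to $\pi_W$ at $t=0$. The cochain $c^t$ is a cocycle for $\pi^t$ which vanishes to infinite order at $t=0$.

Fix $s\in\Sigma$ with $|s|=1$. Near the orbit $\mathcal O$ of $s$, and for small $(\lambda,t)$, Lemma \ref{lem:local} gives a trivialization $\Theta$ of $\pi^t$ and a primitive $b^t$ of $c^t$. In the trivialization, the Taylor coefficients of $b^t$ in $t$ are cocycles. Subtracting their Borel sum, we may assume that $b^t$ vanishes to infinite order at $t=0$.

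Let $q(x)$ be the vector of coefficients of the characteristic polynomial of $x$. Its components are Casimirs of $\pi_W$. On $\Sigma$ it determines $|v|$ and the eigenvalues of $A$, so each of its level sets in $\Sigma$ consists of finitely many orbits. Hence $\mathcal O$ has a small invariant neighborhood $U\subset\{\frac12<|x|<2\}$ such that $q\neq q(s)$ on $\partial U\cap\Sigma$.

Let $\chi^t$ be a nonnegative bump function of $q\circ\Theta$, equal to $1$ near $q(s)$ and with small support. If $\varepsilon$ and $(\lambda,t)$ are small, then $\chi^t$ vanishes near $\partial U\cap\{\rho\leq3\varepsilon\}$. So $\chi^t$ and $e^t=\chi^tb^t$ extend by zero to the cone $\{\rho<3\varepsilon\}$, where they satisfy
\begin{equation}\label{eq:pieces}
d_{\pi^t}\chi^t=0,\qquad d_{\pi^t}e^t=\chi^tc^t.
\end{equation}

Now add up these data for finitely many points $s$, and shrink $\varepsilon$. We obtain a solution of \eqref{eq:pieces}, supported in $\{\frac12<|x|<2\}$, with $\chi^t\geq1$ on the part of the cone where $|x|$ is close to $1$. For small $x$ in the cone define
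\[ \chi(x)=\int_0^\infty\chi^t(x/t)\,\frac{dt}t,\qquad e(x)=\int_0^\infty e^t(x/t)\,\frac{dt}t, \]
where $e^t$ is integrated coefficient by coefficient. Undoing the rescaling in \eqref{eq:pieces} gives $d_\pi\chi=0$ and $d_\pi e=\chi c$.

The substitution $t=|x|/u$ shows that $\chi$ and $e$ are smooth in polar coordinates up to $|x|=0$. It also shows that $\chi$ is positive there and that $e$ is flat. Let $\kappa(\rho)$ equal $1$ for $\rho\leq\varepsilon$ and $0$ for $\rho\geq2\varepsilon$. Then $\kappa e/\chi$ is a smooth flat cochain, and we replace $c$ by $c-d_\pi(\kappa e/\chi)$.

\smallskip
\emph{Step 3: integration along a contracting flow.}
Put $w=Av$. Along the vector field $[x,(0,w)]$ we have
\[ \dot A=vw^T-wv^T,\qquad \dot v=Aw,\qquad \dot w=A^2w-|v|^2w. \]
So the derivative of $|x|^2$ is $-4|w|^2$. Since $|w|^2=-v\cdot Aw\leq|v||Aw|$, we also have
\[ w\cdot\dot w=-|Aw|^2-|v|^2|w|^2\leq-2|w|^3. \]
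Thus $Y_W=|x|^{-2}[x,(0,w)]$ satisfies
\begin{equation}\label{eq:lyapunov}
Y_W(\log|x|)=-2\rho^2,\qquad Y_W(\log\rho)\leq-2\rho(1-2\rho).
\end{equation}

Let $\kappa'(\rho)\geq0$ vanish for $\rho\leq\varepsilon/2$ and equal $1$ for $\rho\geq\varepsilon$. Consider the invariant section
\[ \alpha=\kappa'(\rho)\,|x|^{-2}\sum_iw_i\,dv_i \]
of $\A$, defined for $x\neq0$. Its anchor $Y$ is $\kappa'(\rho)$ times the sum of $Y_W$ and a flat term. By \eqref{eq:lyapunov}, for $|x|$ small:
\begin{itemize}
\item $|x|$ does not increase along $Y$;
\item $Y(\rho)<0$ on $\{\rho=\varepsilon\}$, so $\{\rho\leq\varepsilon\}$ is forward invariant;
\item $Y(\log|x|)\leq-\varepsilon^2$ on $\{\rho\geq\varepsilon\}$.
\end{itemize}

Use the coordinates $(\log|x|,x/|x|,\lambda)$ and the constant frame of $\A$. The coefficients of $\alpha$ are homogeneous of degree zero, and $\pi$ vanishes along $x=0$. Therefore $Y$ and the matrix of the derivation $[\alpha,\cdot\,]$ are bounded, with all their derivatives. The flow $\Phi_\tau$ of this derivation exists for all $\tau\geq0$. By Gronwall's inequality, its derivatives of order at most $k$ are $O(e^{C_k\tau})$.

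If the trajectory $x(\tau)$ of $x$ has entered $\{\rho<\varepsilon\}$ by time $\tau$, then $\Phi_\tau^*c$ and $\Phi_\tau^*i_\alpha c$ vanish near $x$. Otherwise $|x(\tau)|\leq|x|e^{-\varepsilon^2\tau}$. Since $c$ is flat, the derivatives of order at most $k$ of both cochains are
\[ O\bigl(|x|^je^{(C'_k-j\varepsilon^2)\tau}\bigr)\qquad\text{for every }j, \]
with $C'_k$ independent of $j$. Consequently
\[ b=-\int_0^\infty\Phi_\tau^*i_\alpha c\;d\tau \]
is smooth and flat, and extends by zero over $x=0$. It lies in $\C^1(\pi)$: since $\alpha$ is invariant, $\Phi_\tau$ commutes with $\SO(n)$ and preserves the sections $dA_{ij}$. By Cartan's formula,
\[ d_\pi b=-\int_0^\infty\frac d{d\tau}\Phi_\tau^*c\;d\tau=c. \]
This completes the induction.\qed

\subsection{The normal form}

\begin{proof}[Proof of Theorem \ref{thm:3}]
Reduce $P$ to a principal $K$-bundle $Q$, which is homotopy equivalent to $P$. By Theorem \ref{thm:levi}, it suffices to find a $K$-equivariant Poisson diffeomorphism from $N$ to $\g^*$, defined near $0$, which matches the moment maps.

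Write $\g=\kk\oplus\p$ with $\p$ invariant under $K$. Take as coordinates on $N$ the moment map $\mu$ and the linear projection $v$ to $\p^*$. All brackets involving $\mu$ are then linear. If $\dim\p\leq1$, we are done.

Let $n\geq3$. By Remark \ref{rem:product}, $\pi_N=\pi_\cc+\pi'$, where $\pi'$ is a $K$-invariant family on $W_n$ with parameter $\xi\in\cc^*$. Consider the $K$-invariant families
\[ \pi'_t(x,\xi)=t^{-1}\pi'(tx,t\xi). \]
Since $\pi'$ vanishes along $x=0$, they depend smoothly on $t\in\R$ and join $\pi_W$, at $t=0$, to $\pi'$, at $t=1$.

Apply Theorem \ref{thm:vanishing}, with parameters $(\xi,t)$, near each point $(0,t_0)$. A partition of unity in $t$ and averaging over $K$ give $K$-invariant vector fields $X_t\in\C^1(\pi'_t)$ with
\[ \frac{d}{dt}\pi'_t=[\pi'_t,X_t],\qquad 0\leq t\leq1. \]
They vanish along $x=0$ by $\SO(n)$-invariance, so their flow exists up to time $1$ near the origin. This flow is equivariant, preserves $\mu$ and $\pi_\cc$, and carries $\pi_W$ to $\pi'$.
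\end{proof}

\begin{proof}[Proof of sufficiency in Theorem \ref{thm:1}]
We use the notation of Section \ref{sec:transgression}. As $\partial$ is injective, the periods of $\sigma$ form a lattice $\Gamma$ in $\operatorname{im}\partial$. So $\sigma$ is the curvature of a principal $\z/\Gamma$-bundle $P_\z$. Then $A_S$ is the Atiyah algebroid of $P=P_\s\times_SP_\z$.

A maximal compact subgroup of the structure group is $K=K_\s\times\operatorname{im}\partial/\Gamma$. In both cases (a) and (b), $K_\s$ is semisimple. Hence $H^2(K)=\wedge^2H^1(K)$, and the transgression $H^1(K)\to H^2(S)$ is an isomorphism. The Serre spectral sequence gives $H^1(P)=H^2(P)=0$.

Theorem \ref{thm:3} now applies. In case (a) we have $G=K$ or $n=1$, and in case (b) we have $n=2m+1$.
\end{proof}

\section{Linearization of couplings II}

We now prove necessity in Theorem \ref{thm:1}. We keep the notation of Section \ref{sec:transgression}, but drop the subscript $\s$ from $G_\s,K_\s,P_\s,Q_\s$. We identify $\g^*$ with $\g$ by an invariant form, and let $\ell$ be the real rank of $\s$.

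\subsection{Defects}
Let $q=(q_1,\dots,q_r)$ be homogeneous generators of the invariant polynomials on $\g$. They define Casimirs of $L_\lin$.

Let $x\in\g$ be semisimple. By the slice theorem \cite{Lu}, for every small ball $O$ around $q(x)$ there is a $G_x$-invariant neighborhood $U$ of $x$ in $\g_x$ such that
\[ \mathcal T=P\times_{G_x}U \]
embeds as an open and closed subset of $q^{-1}(O)\subset E$. We call $\mathcal T$ a \emph{tube} around $S_x$. If $x$ is regular, then $q:U\to O$ is a diffeomorphism and $\mathcal T=S_x\times U$.

The \emph{core} of $S_x$ is the compact set $Q/K_x$, where $K_x=K\cap G_x$. For all the elements $x$ used below, $G_x$ is stable under the Cartan involution. The inclusion of the core in $S_x$ is then a homotopy equivalence.

\begin{defn}
A \textbf{defect} of a Poisson or Dirac structure on an open subset of $E$ is one of the following:
\begin{enumerate}
\item[(R)] a point whose leaf has larger dimension than all leaves of $L_\lin$;
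\item[(H)] a loop with nontrivial holonomy, in a leaf of the same dimension as the regular leaves of $L_\lin$;
\item[(A)] a real combination $c$ of spheres in one leaf $(S',\omega')$, with $\partial c=0$ and $\int_c(\omega'-p^*\omega_S)\neq0$.
\end{enumerate}
\end{defn}

The linear model has no defects. For (H) this holds because $q$ is a submersion at regular elements \cite{Ko}, and for (A) it follows from \eqref{eq:area}. An isomorphism around $S$ takes defects close to $S$ to defects, since near $S$ it commutes with $p$ up to homotopy.

\begin{lem}\label{lem:patch}
Let $x\neq0$ be semisimple. Suppose that for every $t>0$ and every tube $\mathcal T$ around $S_{tx}$ there is a smooth family of Dirac structures $L^\epsilon$ on $E$ such that:
\begin{enumerate}[(i)]
\item $L^0=L_\lin$, and $L^\epsilon=L_\lin$ outside a closed subset of $E$ contained in $\mathcal T$;
\item for $\epsilon\neq0$, $L^\epsilon$ has a defect lying on the core of $S_{tx}$.
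\end{enumerate}
Then the first jet is not sufficient.
\end{lem}

\begin{proof}
Since $q(x)\neq0$, there are $t_j\to0$ and disjoint balls $O_j\ni q(t_jx)$ not containing $0$. Fix a compact neighborhood of $S$ on which $L_\lin$ is a Poisson structure $\pi_\lin$. Choose $\epsilon_j\neq0$ so small that, on this neighborhood, the $j$-th structure $L^{\epsilon_j}$ is a Poisson structure $\pi_j$ with $\|\pi_j-\pi_\lin\|_{C^j}\leq2^{-j}$.

The differences $\pi_j-\pi_\lin$ have disjoint supports, which avoid $S$. Hence
\[ \pi=\pi_\lin+\sum_j(\pi_j-\pi_\lin) \]
is a smooth Poisson structure with the same infinite jet along $S$ as $\pi_\lin$. It has defects in every neighborhood of $S$, so it is not linearizable.
\end{proof}

\subsection{Areas of spheres}
The simple Lie algebras of real rank one are $\so(n,1)$, $\mathfrak{su}(n,1)$, $\mathfrak{sp}(n,1)$ and $\mathfrak f_{4(-20)}$. All of them have a compact Cartan subalgebra, except $\so(2m+1,1)$. The maximal compact subalgebra is semisimple, except for $\mathfrak{su}(n,1)$, where its center is a line. Here $\sltwo$ counts as $\mathfrak{su}(1,1)$.

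\begin{prop}\label{prop:area}
Assume that $\ell\leq1$ and $\g\neq\sltwo$. The first jet is not sufficient if $\partial$ is not injective on $H_2(S)$, or if $\s$ has a factor $\so(2m,1)$ with $m\geq2$, $\mathfrak{sp}(n,1)$ or $\mathfrak f_{4(-20)}$.
\end{prop}

\begin{proof}
Let $T\subset K$ be a maximal torus, and let $e\in\{0,1\}$ be the dimension of the center of $K$. Put $w=1$ if $\s$ is noncompact and $\tf$ is a Cartan subalgebra of $\s$, and $w=0$ otherwise. Then $w\geq e$, and $w>e$ for the factors listed in the statement.

Choose $x\neq0$ in $\tf\oplus\z$ on which no root of $\kk$ vanishes. If $w=1$, require also that a chosen noncompact root vanishes on $x$. This is possible because $\g\neq\sltwo$ and a noncompact root is not proportional to a compact one.

The core of $S_x$ is $Q/T$. It is simply connected, and
\[ b_2(Q/T)=b_2(S)+\dim T-e. \]
Over the core, the bundle $P\to S_x$ reduces to $T$. So the transgression of $S_x$ takes values in the image of $\tf\oplus\partial H_2(S)$ in $\g_x/[\g_x,\g_x]$. If $w=1$, the coroot of the chosen root spans a line of $\tf$ contained in $[\g_x,\g_x]$. The kernel of the transgression of $S_x$ therefore has dimension at least
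\[ \dim\ker\bigl(\partial|_{H_2(S)}\bigr)+w-e>0. \]

Choose $c\neq0$ in this kernel, and a closed $2$-form $\beta$ on $S_x$ with $\int_c\beta\neq0$. Pull $\beta$ back to a tube $\mathcal T$. Let $\chi$ be a bump function of $q$, supported in $O$ and equal to $1$ near $q(x)$. Extend $\chi\beta$ by zero outside $\mathcal T$.

Since $\chi$ is a Casimir, $L^\epsilon=e^{\epsilon\chi\beta}L_\lin$ is a Dirac structure by (D1). Near $S_x$ the form $\chi\beta$ is closed, so we still have $\partial c=0$. But the area of $c$ has changed by $\epsilon\int_c\beta$, which is a defect of type (A). The same construction works for all multiples $tx$, and Lemma \ref{lem:patch} applies.
\end{proof}

\subsection{Rank and holonomy}
Let $\h=\tf_0\oplus\af\oplus\z$ be a Cartan subalgebra, stable under the Cartan involution, with $\tf_0\subset\kk$ and $\af$ split of dimension $\ell$. Let $x\in\h$ be regular. By \eqref{eq:leafform}, the leaves in a tube $S_x\times U$ have $2$-forms
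\[ \omega_S+\langle\lambda,F\rangle,\qquad\lambda\in U, \]
where $F\in\Omega^2(S_x;\h)$ is closed. It is the sum of $\sigma$ and the curvature of $P\to S_x$. Set
\[ \mathfrak n=\{\lambda\in\h^*:\langle\lambda,F\rangle\text{ is exact}\}. \]
Over the core, the structure group of $P\to S_x$ reduces to $K_x$, so $\af^*\subset\mathfrak n$. The annihilator of $\partial H_2(S)$ in $\z^*$ is also contained in $\mathfrak n$. Hence
\begin{equation}\label{eq:kernel}
\dim\mathfrak n\geq\ell+\dim\operatorname{coker}\partial.
\end{equation}

\begin{prop}\label{prop:rank}
The first jet is not sufficient if $\dim\mathfrak n\geq2$, or if $\dim\mathfrak n=1$ and $H^1(S_x)\neq0$.
\end{prop}

\begin{proof}
Write $\lambda=(y,\lambda')$, where the $y_i$ are linear coordinates along $\mathfrak n$. The corresponding components of $F$ are exact, say $F_i=d\theta_i$. On the tube put
\[ \Omega=\omega_S+\langle\lambda',F\rangle+\sum_id(y_i\theta_i). \]
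The form $d\Omega$ vanishes on the level sets of $\lambda'$. So if $\mathcal D$ is a Dirac structure on the tube having $\lambda'$ as Casimirs, then $e^\Omega\mathcal D$ is also a Dirac structure. If $\mathcal D$ is the foliation by the sets $S_x\times\lambda$, with zero $2$-forms, then $e^\Omega\mathcal D=L_\lin$. We deform $\mathcal D$, using a function $\chi(\lambda)$ with compact support in $U$.

If $\dim\mathfrak n\geq2$, take
\[ \mathcal D^\epsilon=TS_x\times\mathrm{graph}\bigl(\epsilon\chi\,\partial_{y_1}\wedge\partial_{y_2}\bigr),\qquad\chi(x)\neq0. \]
This produces a defect of type (R) on the core.

If $\dim\mathfrak n=1$, let $\eta$ be a closed $1$-form on $S_x$ which is not exact. Let $\mathcal D^\epsilon$ be the foliation
\[ d\lambda'=0,\qquad dy_1=\epsilon\chi\,\eta, \]
where $\chi(x)=0$ and $a=\partial_{y_1}\chi(x)\neq0$. Then $S_x$ is still a leaf. Its linear holonomy along a loop $\gamma$ in the core is $\exp(\epsilon a\int_\gamma\eta)$, which produces a defect of type (H).

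In both cases Lemma \ref{lem:patch} applies to $L^\epsilon=e^\Omega\mathcal D^\epsilon$.
\end{proof}

Suppose that $\ell=1$ and that $\s$ has a factor $\mathfrak{su}(n,1)$. Let $\kappa\neq0$ be a character of $\kk$. The form $d\langle\kappa,\theta\rangle$ on $Q$ descends to $S$ and defines a class $c_\kappa\in H^2(S)$.

\begin{prop}\label{prop:hermitian}
In this situation, the first jet is not sufficient if $\partial$ is injective on $H_2(S)$, or if $\g=\sltwo$.
\end{prop}

\begin{proof}
Assume first that $c_\kappa=[\langle\zeta,\sigma\rangle]$ for some $\zeta\in\z^*$. This is automatic if $\partial$ is injective. Then
\[ \lambda_1=(\kappa|_{\tf_0},0,-\zeta)\in\mathfrak n. \]
If $\lambda_1\neq0$, it is independent of $\af^*$, so $\dim\mathfrak n\geq2$. If $\lambda_1=0$, then $d\langle\kappa,\theta\rangle=d\nu$ for some $\nu\in\Omega^1(S)$, and $\langle\kappa,\theta\rangle-\nu$ descends to a closed $1$-form on the core. It is not exact, since it restricts to a nonzero invariant form on the fiber $K/K_x$. In either case Proposition \ref{prop:rank} applies.

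There remains the case $\g=\sltwo$ with $c_\kappa\neq0$. Choose $c\in\pi_2(S)$ with $\langle c_\kappa,c\rangle\neq0$, and a closed $2$-form $\beta$ on $S$ with $\int_c\beta=1$. Let $f$ be the quadratic Casimir which is positive on elliptic elements. The structure $e^{f\beta}L_\lin$ has the same first jet and the same leaves as $L_\lin$.

The elliptic leaves are homotopy equivalent to $S$, so $c$ lifts to them. The remaining leaves other than $S$ are homotopy equivalent to the circle bundle $Q$, and $c$ does not lift to them. On one of the two elliptic cones, the area of the lift of $c$ minus $\int_c\omega_S$ equals
\[ a\sqrt f\quad\text{for }L_\lin,\qquad a\sqrt f+f\quad\text{for }e^{f\beta}L_\lin, \]
with $a\neq0$. On the other cone, $a$ changes sign.

A linearization $\Phi$ would therefore satisfy $a^2\,f\circ\Phi=(a\sqrt f+f)^2$ on the first cone, near $S$. Then $f^{3/2}$ would extend smoothly across the boundary of the cone. This is impossible, because $df\neq0$ on that boundary away from $S$.
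\end{proof}

\subsection{The classification}

\begin{proof}[Proof of necessity in Theorem \ref{thm:1}]
Suppose that the first jet is sufficient. By \eqref{eq:kernel} and Proposition \ref{prop:rank},
\[ \ell+\dim\operatorname{coker}\partial\leq1. \]
By Proposition \ref{prop:hermitian}, $\g\neq\sltwo$. Proposition \ref{prop:area} then shows that $\partial$ is injective, and that a noncompact factor of $\s$ can only be $\so(2m+1,1)$ or $\mathfrak{su}(n,1)$. Proposition \ref{prop:hermitian} excludes $\mathfrak{su}(n,1)$. If $\ell=0$ we are in case (a), and if $\ell=1$ we are in case (b).
\end{proof}

Theorem \ref{thm:2} is the case where $S$ is a point.

\begin{ex}
Let $S$ be a point and $\g=\so(4,1)$. An infinitesimal rotation $x$ of a spacelike plane has centralizer $\so(2)\oplus\so(2,1)$. The core of its orbit is the Grassmannian of oriented planes in $\R^4$, that is, $\mathbb S^2\times\mathbb S^2$. With suitable orientations, the difference of the two spheres has zero transgression, so their areas are equal. Proposition \ref{prop:area} makes these areas unequal on a sequence of orbits converging to the origin, without changing the leaves or the Taylor series at $0$.
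\end{ex}

\begin{ex}
Let $S=\mathbb{CP}^k$, with $k\geq1$, and $\g=\R\oplus\so(2m+1,1)$, with $m\geq1$. By Theorem \ref{thm:2}, $\g$ is not sufficient at a point. By Theorem \ref{thm:1}, a first jet along $S$ with isotropy $\g$ is nevertheless sufficient whenever $\partial\neq0$. If we replace $\so(2m+1,1)$ by $\so(2m,1)$, no first jet along $S$ is sufficient.
\end{ex}

\appendix

\section{Inner actions and transversals}\label{app}

Let $\A\to M$ be a Lie algebroid. An \textbf{inner action} of a compact Lie group $K$ is an action by automorphisms, together with an equivariant, fiberwise injective map $j:\kk\to\Gamma(\A)$ such that the derivations $[j(\xi),\cdot\,]$ generate the action. A cochain is \textbf{basic} if it is $K$-invariant and is annihilated by contraction with every $j(\xi)$. For a family, $K=\SO(n)$ and the sections $j(\xi)$ are spanned by the $dA_{ij}$.

Let $m\in M$ have stabilizer $H$. Let $N$ be an $H$-invariant submanifold through $m$ whose tangent space at $m$ is complementary to the leaf. Near $m$, the algebroid $\A_N=\sharp^{-1}(TN)$ inherits an inner action of $H$.

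\begin{prop}\label{prop:transversal}
Let $c$ be a basic cocycle of $\A$, defined near $K\cdot m$. If its restriction to $\A_N$ has a basic primitive near $m$, then $c$ has a basic primitive near $K\cdot m$.
\end{prop}

\begin{proof}
After shrinking $N$, the set $N'=K\cdot N\cong K\times_HN$ is a submanifold transverse to the leaves. Along $N$ we have
\[ \A_{N'}=\A_N+j(\kk),\qquad\A_N\cap j(\kk)=j(\h). \]
So restriction identifies the $K$-basic cochains of $\A_{N'}$ with the $H$-basic cochains of $\A_N$. Hence $c|_{\A_{N'}}=db$ with $b$ basic.

We use the splitting theorem of \cite[\S4]{BLM}. There is a section $\epsilon$ of $\A$, vanishing on $N'$, whose anchor is Euler-like along $N'$. For any such section, the flow $\Psi_t$ of $[\epsilon,\cdot\,]$ at time $\log t$ extends smoothly to $t=0$ near $N'$, and $\Psi_0$ is a Lie algebroid retraction onto $\A_{N'}$.

By averaging we may take $\epsilon$ to be $K$-invariant. Then $\Psi_t$ commutes with $K$ and preserves the sections $j(\xi)$. By Cartan's formula,
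\[ c=d\Bigl(\Psi_0^*b+\int_0^1\Psi_t^*\,i_\epsilon c\;\frac{dt}t\Bigr). \]
The integrand is smooth because $\epsilon$ vanishes on $N'$, and both terms are basic.
\end{proof}

\end{document}
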